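# Nonsymmetric Macdonald positivity: the conjectures of Knop and Lapointe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Knop's positivity conjecture for composition Kostka functions, including its marked refinement, and Lapointe's positivity conjecture for $m$-symmetric Macdonald polynomials. Alexandersson showed that flagged LLT polynomials and modified nonsymmetric Macdonald polynomials are not atom positive. We prove that they are positive in the basis dual to Schubert polynomials. All three results follow from one vanishing theorem on the Springer resolution.

## 1. Results

Macdonald's positivity conjecture was proved by Haiman [H], and again by Grojnowski and Haiman [GH] through the Schur positivity of LLT polynomials. Three nonsymmetric strengthenings have been proposed.

1. In 2004 Knop [K2] conjectured the positivity of Kostka functions indexed by two compositions. For two partitions this is Haiman's theorem, and for $q=0$ it is Kazhdan–Lusztig positivity.
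2. In 2022 Lapointe [L] conjectured the positivity of $m$-symmetric Kostka coefficients. Lapointe and Pena [LP] proved the case $t=1$.
3. Blasiak, Haiman, Morse, Pun and Seelinger [BH1] constructed flagged LLT polynomials and modified nonsymmetric Macdonald polynomials. They proved monomial positivity and conjectured Demazure atom positivity. Alexandersson [A] disproved that conjecture.

To my knowledge the first two conjectures were open. We prove both in full, and we prove a corrected form of the third. We do not give combinatorial rules for the coefficients.

### 1.1 Notation

Put $t=v^2$ and $\mathbb K=\mathbb Q(q,v)$. Permutations act on $\mathbb Z^n$ by $(w\mu)_{w(i)}=\mu_i$. The unit vectors are $\varepsilon_i$, and $\varepsilon_I=\sum_{i\in I}\varepsilon_i$. Let $\mu^+$ and $\mu^-$ be the decreasing and increasing rearrangements of $\mu$. Let $w_\mu$ be the shortest permutation with $w_\mu\mu^+=\mu$. Its length is $\operatorname{inv}\mu=\#\{i<j:\mu_i<\mu_j\}$.

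On Laurent polynomials in $x_1,\dots,x_n$, with $\partial_i$ the divided difference, define
$$T_i=t+(x_{i+1}-tx_i)\partial_i,\qquad \tau_i=v^{-1}T_i,\qquad \omega=\tau_{n-1}\cdots\tau_1x_1 .$$
The *$t$-atoms*, or nonsymmetric Hall–Littlewood polynomials, are $\mathcal A_\mu=T_{w_\mu}x^{\mu^+}$. Put $M^\mu=v^{-\operatorname{inv}\mu}\mathcal A_\mu$, and let $(\,,)_n$ be the bilinear form for which the $M^\mu$ are orthonormal.

### 1.2 Knop's conjecture

The operators $\tau_i^{-1}$ and $\omega$ make the Laurent polynomials into the spherical module of the extended affine Hecke algebra, with standard basis $M^\mu$. Let $\underline M^\lambda=\sum_\kappa m_{\kappa\lambda}M^\kappa$ be its Kazhdan–Lusztig basis, normalized by $m_{\lambda\lambda}=1$ and $m_{\kappa\lambda}\in v\mathbb Z[v]$ for $\kappa\ne\lambda$.

Knop's integral nonsymmetric Macdonald polynomials [K1, K2] are given by $\tilde E_0=1$ and
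$$\tilde E_\mu=\bigl(\Phi_m-q^{\mu_m}t^{m+1-j}\,\bar\Phi_m\bigr)\tilde E_{\mu^\flat}.\tag{1.1}$$
Here $\mu_m$ is the last nonzero entry of $\mu\in\mathbb N^n$, $j=\#\{i:\mu_i\ge\mu_m\}$, and
$$\mu^\flat=(\mu_m-1,\mu_1,\dots,\mu_{m-1},0,\dots,0),\qquad \Phi_m=\tau_{m-1}\cdots\tau_1x_1,\qquad \bar\Phi_m=\tau_m\cdots\tau_{n-1}\omega .$$
For compositions $\lambda,\mu$, padded with zeros, the composition Kostka function is the $v$-adic limit
$$K_{\lambda\mu}=\lim_{n\to\infty}(\underline M^\lambda,\tilde E_\mu)_n .$$

**Theorem A.** *We have $K_{\lambda\mu}\in\mathbb N[q,v]$. More precisely, each of the $2^{|\mu|}$ terms obtained by expanding (1.1) contributes an element of $\mathbb N[q,v]$.*

The second assertion is Knop's refinement by marked diagrams.

### 1.3 Lapointe's conjecture

Put $\mathbf x=x_1+x_2+\cdots$. Let $\mathcal P_m$ be the span of the products $f\,\phi[\mathbf x]$, where $f\in\mathbb K[x_1,\dots,x_m]$ and $\phi$ is a symmetric function. Lapointe's scalar product and plethysm on $\mathcal P_m$ are
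$$(f\phi[\mathbf x],\,g\psi[\mathbf x])=(f,g)_m\langle\phi,\psi\rangle_{\rm Hall},\qquad \varphi(f\phi[\mathbf x])=f\,\phi[\mathbf x/(1-t)].$$

An $m$-partition is a pair $(b;\kappa)$ with $b\in\mathbb N^m$ and $\kappa$ a partition. Its diagram is that of the partition $\gamma=b\cup\kappa$, with a circle labelled $i$ after the row $b_i$. Among equal rows, those with circles come first, in order of label. Let $k_i$ be the number of circles in rows $1,\dots,i$. The dual $m$-symmetric Schur function is
$$s^*_{b;\kappa}=T_{w_b}\det\bigl(h_{\gamma_i-i+j}[\mathbf x+x_1+\dots+x_{k_i}]\bigr).$$
Let $J_{a;\lambda}\in\mathcal P_m$ be the integral $m$-symmetric Macdonald polynomial, recalled in §7. The coefficient of the $m$-symmetric Schur function $s_{b;\kappa}$ in $\varphi J_{a;\lambda}$ is
$$K_{(b;\kappa),(a;\lambda)}=t^{-\operatorname{inv}b}\,(s^*_{b;\kappa},\varphi J_{a;\lambda}).$$

**Theorem B.** *We have $K_{(b;\kappa),(a;\lambda)}\in\mathbb N[q,t]$.*

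### 1.4 Flagged LLT polynomials

Let $J$ be a decomposition of $\{1,\dots,n\}$ into intervals, called *blocks*. A vector is *$J$-strict* if it is strictly decreasing on each block. We encode a tuple of skew shapes with $n$ rows as $\nu=(J,b,c)$, where $b,c\in\mathbb Z^n$ are $J$-strict and $c\le b$ entrywise. The blocks are the components of the tuple.

The cell $(i,p)$ has row $i$ and content $p$. It is a *box* if $c_i\le p<b_i$, and a *flag cell* if $p=b_i$. A tableau is a filling $U$ of the boxes with $U(i,p)\le U(i,p+1)$ and $U(i,p)<U(i+1,p-1)$ within each block.

For rows $i,j$ in different blocks, $(i,p)$ *attacks* $(j,p)$ if $j>i$, and attacks $(j,p+1)$ if $j<i$. An inversion of $U$ is a pair of boxes $s,s'$ such that $s$ attacks $s'$ and $U(s)>U(s')$.

List the rows as $u(1),\dots,u(n)$ in decreasing lexicographic order of $(b_i,i)$. Row $u(k)$ has *flag* $k$. For alphabets $X_1<\dots<X_n$, let $G_\nu[X_1,\dots,X_n;t]$ be the generating function, by inversions, of tableaux in which the row with flag $k$ uses only $X_1,\dots,X_k$. The definitions give:

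> **(F)** If a box and a flag cell attack, in either order, then the row of the box has the smaller flag.

Counting inversions with flag cells would therefore only multiply $G_\nu$ by a power of $t$. Up to such a power, $G_\nu$ is the flagged LLT polynomial of [BH1] with the standard compatible permutation.

Put $Z_k=z_k+\dots+z_n$ and $\Omega=\sum_rh_r$. Index Schubert polynomials by their codes, and define $D_a$ by
$$\Omega\Bigl[\sum_kX_kZ_k\Bigr]=\sum_{a\in\mathbb N^n}D_a[X_1,\dots,X_n]\;\mathfrak S_{(a_n,\dots,a_1)}(z_n,\dots,z_1).\tag{1.2}$$
For $\eta\in\mathbb N^r$ and a partition $\lambda$, put $D_{\eta|\lambda}=D_{(\eta,\lambda)}[\xi_1,\dots,\xi_r,Y,0,\dots,0]$.

**Theorem C.**

1. *Every $G_\nu$ is an $\mathbb N[t]$-combination of the $D_a$.*
2. *Every modified nonsymmetric Macdonald polynomial $\mathsf H_{\eta|\lambda}(\xi,Y;q,t)$ of [BH1] is an $\mathbb N[q,t]$-combination of the $D_{\eta'|\lambda'}$.*
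3. *Every Schubert polynomial is an $\mathbb N[t]$-combination of $t$-atoms.*

We check in §4 that the $D_a[\xi_1,\dots,\xi_n]$ form a monomial-positive basis, and that each Weyl symmetrizes to a Schur polynomial or to zero. Thus parts 1 and 2 strengthen LLT and Macdonald positivity, as atom positivity was intended to do. By [A], part 3 fails for key polynomials.

### 1.5 Sources

We use Bezrukavnikov's exotic sheaves [B], the braid group action of Bezrukavnikov and Riche [BR], the parabolic functors studied by Achar and Riche [AR1], and a lemma of Watanabe [W]. Only Theorem A uses Kazhdan–Lusztig theory.

The description of LLT polynomials as Hecke algebra matrix coefficients comes from [LT, GH, BH1]; §4 proves the form we need. The moves in §5 are modelled on the operators of Carlsson and Mellit [CM]; see also [BH2].

## 2. Hecke algebra preliminaries

The $\tau_i$ satisfy the braid relations and
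$$\tau_i^2=1+(v-v^{-1})\tau_i,\qquad \tau_ix_i\tau_i=x_{i+1}.$$
Each $\tau_i$ commutes with multiplication by $s_i$-symmetric functions, and $\tau_if=vf$ exactly when $f$ is $s_i$-symmetric.

**Lemma 2.1.** *Let $\zeta=s_{n-1}\cdots s_1$. For every permutation $w$,*
$$\omega\tau_w=\tau_{\zeta w}\,x_{w^{-1}(1)}.\tag{2.1}$$
*Consequently $\omega^k=\tau_{\zeta^k}x_1\cdots x_k$ for $0\le k\le n$, and $\omega M^\mu=M^{(\mu_2,\dots,\mu_n,\mu_1+1)}$.*

*Proof.* Put $j=w^{-1}(1)$ and write $w=w's_1\cdots s_{j-1}$ with $w'(1)=1$. Then $\zeta w=(\zeta w'\zeta^{-1})s_{n-1}\cdots s_j$, and lengths add in both factorizations. Now (2.1) follows from $\omega\tau_i=\tau_{i-1}\omega$ for $i\ge2$ and from $\omega\tau_1\cdots\tau_{j-1}=\tau_{n-1}\cdots\tau_jx_j$. Iteration gives the formula for $\omega^k$.

If $w=w_\mu$, then $j$ is the first position of $\mu_1$ in $\mu^+$. So $\mu^++\varepsilon_j$ is decreasing, and $\zeta w=w_{(\mu_2,\dots,\mu_n,\mu_1+1)}$. ∎

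From now on $z_i=x_i^{-1}$. Define the constant term pairing
$$\langle g,f\rangle_n=\operatorname{CT}\Bigl(gf\prod_{i<j\le n}\frac{1-x_i/x_j}{1-tx_i/x_j}\Bigr),$$
expanding the kernel in powers of $t$. The kernel is $(x_{i+1}-x_i)/(x_{i+1}-tx_i)$ times an $s_i$-symmetric series, so each $T_i$ is self-adjoint. If $g$ is polynomial in $z_n$ and $f$ does not involve $x_n$, then
$$\langle g,f\rangle_n=\langle g|_{z_n=0},f\rangle_{n-1}.\tag{2.2}$$

## 3. The vanishing theorem

### 3.1 The category and its functors

Let $B\subset GL_n(\mathbb C)$ be the lower triangular group, $\mathfrak n$ the space of strictly lower triangular matrices, and $R=\mathbb C[\mathfrak n]$. Let $\mathcal D$ be the bounded derived category of finitely generated graded $B$-equivariant $R$-modules. These modules are the same as graded equivariant coherent sheaves on $T^*(GL_n/B)$.

Write $\langle1\rangle$ for the shift raising degrees by one, $\theta_\mu=\mathbb C_\mu\otimes-$, and $\mathcal O(\mu)=\theta_\mu R$. The objects $\mathcal O(\mu)\langle k\rangle$ generate $\mathcal D$, and we identify their classes with $t^kx^\mu$. The graded space $\operatorname{Ext}^k$ collects morphisms of all internal degrees, and $\chi$ is its graded Euler characteristic. An object is *filtered* by a family if it is an iterated extension of grading shifts of members of the family.

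The space $\operatorname{Ext}^\bullet(\mathcal O(\lambda),\mathcal O(\mu))$ is computed by the weight zero part of $\bigwedge^\bullet\mathfrak n^*\otimes R\otimes\mathbb C_{\mu-\lambda}$. This gives two facts.

* We have $\chi(\mathcal O(\lambda),Y)=\langle z^\lambda,[Y]\rangle_n$.
* The space $\operatorname{Ext}^\bullet(\mathcal O(\lambda),\mathcal O(\mu))$ vanishes unless $\lambda-\mu$ is a sum of positive roots, and it is $\mathbb C$ if $\lambda=\mu$.

Let $\mathcal D_{<r}$ be the thick subcategory generated by the $\mathcal O(\mu)\langle k\rangle$ with Euclidean norm $\|\mu\|<r$.

Given blocks $J$, let $P\supset B$ be the corresponding parabolic subgroup and $\iota:\mathfrak n_J\to\mathfrak n$ the inclusion of its nilradical. Let $W_J$ be its Weyl group, with longest element $w_J$. With $\rho=(n-1,\dots,0)$, put
$$\Pi_J=\theta_{w_J\rho}\,\iota_*\operatorname{Res}^P_B\;\circ\;R\operatorname{Ind}_B^P\,L\iota^*\,\theta_{-\rho}.$$
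This functor commutes with tensoring by $GL_n$-modules. The canonical bundle of $P/B$ and the determinant of the normal bundle of $\iota$ both have weight $w_J\rho-\rho$. By Grothendieck duality, the two displayed factors are therefore biadjoint up to shifts. Hence
$$\operatorname{Ext}^\bullet(X,\Pi_JY)\cong\operatorname{Ext}^\bullet(\Pi_JX,Y)\quad\text{up to shifts.}\tag{3.1}$$

**Lemma 3.1.** *The functor $\Pi_J$ preserves each $\mathcal D_{<r}$. If $\mu$ repeats an entry within a block, then $\Pi_J\mathcal O(\mu)=0$. If $\mu$ is $J$-strict, then $\Pi_J\mathcal O(\mu)$ is an iterated extension of objects of $\mathcal D_{<\|\mu\|}$ and of one copy of*
$$\mathcal O(w\mu)\langle k\rangle[k],\qquad k=\ell(w_J)-\ell(w),$$
*for each $w\in W_J$.*

*Proof.* By Bott's theorem, $R\operatorname{Ind}_B^P\mathbb C_{\mu-\rho}$ vanishes if $\mu$ repeats an entry within a block. Otherwise it is a cohomological shift of the irreducible Levi module $V_J(\mu'-\rho)$, where $\mu'\in W_J\mu$ is $J$-strict. There is no shift if $\mu=\mu'$.

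Resolve $\mathbb C[\mathfrak n_J]$ by its Koszul complex. The module $\mathbb C_{w_J\rho}\otimes\bigwedge^\bullet(\mathfrak n/\mathfrak n_J)^*$ has the character of $V_J(\rho)$, and the weight $w\rho$ occurs in exterior degree $\ell(w_J)-\ell(w)$. Finally, $V_J(\mu'-\rho)\otimes V_J(\rho)$ has each weight $w\mu'$ once, and its other weights have smaller norm. ∎

Write $\Pi_i$ and $P_i$ when the only nontrivial block is $\{i,i+1\}$. We use the following facts from [BR] and [MR1, §3.1]. In the notation of [MR1], our $S_i$ is $\mathbb S^{s_i}\langle1\rangle$ and our $\langle1\rangle$ is $\langle2\rangle$.

**(B1)** There are autoequivalences $S_i$ of $\mathcal D$ satisfying the braid relations and $S_i\theta_{\varepsilon_i}S_i\cong\theta_{\varepsilon_{i+1}}\langle1\rangle$. The kernel of $S_i$ is supported on the fibre product over $GL_n/P_i$, so $S_i$ commutes with tensoring by $P_i$-modules.

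**(B2)** There are distinguished triangles
$$X\langle1\rangle\to S_iX\to\Pi_iX\to,\qquad \Pi_iX\to S_i^{-1}X\langle1\rangle\to X\to .$$

**(B3)** If $\mu_i>\mu_{i+1}$, then $S_i\mathcal O(\mu)\cong\mathcal O(s_i\mu)$ modulo $\mathcal D_{<\|\mu\|}$.

It follows that $S_i$ acts on classes by $T_i$, that $S_i^{\pm1}$ preserve each $\mathcal D_{<r}$, and that
$$S_i\mathcal O(\mu)\cong\begin{cases}\mathcal O(\mu)\langle1\rangle&\text{if }\mu_i=\mu_{i+1},\\ \mathcal O(s_i\mu)&\text{if }\mu_i=\mu_{i+1}+1.\end{cases}\tag{3.2}$$

### 3.2 Standard and costandard objects

Define
$$\nabla_\mu=S_{w_\mu}\mathcal O(\mu^+),\qquad \Delta_\mu=S_u\mathcal O(\mu^-)\langle-\ell(u)\rangle\quad\text{for any $u$ with }u\mu^-=\mu .$$
By (3.2), the choice of $u$ does not matter. We have $[\nabla_\mu]=\mathcal A_\mu$. Up to grading shifts, these are the exotic costandard and standard objects of [B, MR1]. The next lemma is known; the proof fixes our normalizations.

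**Lemma 3.2.**

(a) *$\nabla_\mu\cong\mathcal O(\mu)$ modulo $\mathcal D_{<\|\mu\|}$. For $X\in\mathcal D_{<\|\mu\|}$ we have $\operatorname{Ext}^\bullet(X,\nabla_\mu)=0=\operatorname{Ext}^\bullet(\Delta_\mu,X)$.*

(b) *$\operatorname{Ext}^\bullet(\Delta_\gamma,\nabla_\mu)$ is $\mathbb C$, in bidegree $(0,0)$, if $\gamma=\mu$. It is zero otherwise.*

*Proof.* The first claim follows from (B3). If $\beta$ is a nonzero sum of positive roots, then $\mu^++\beta$ and $\mu^--\beta$ have norm greater than $\|\mu\|$. This gives the vanishing in (a) for $\mathcal O(\mu^+)$ and $\mathcal O(\mu^-)$. Applying the $S_i$ gives the general case. The same observation, together with (a), proves (b) for increasing $\gamma$.

Suppose (b) holds for $\gamma$, and $\gamma_i<\gamma_{i+1}$. Then
$$\operatorname{Ext}^\bullet(\Delta_{s_i\gamma},\nabla_\mu)=\operatorname{Ext}^\bullet(\Delta_\gamma,S_i^{-1}\nabla_\mu\langle1\rangle).$$
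If $\mu_i\le\mu_{i+1}$, then $S_i^{-1}\nabla_\mu$ is a grading shift of $\nabla_{s_i\mu}$, and the space is zero. Otherwise $\operatorname{Ext}^\bullet(\Delta_\gamma,\nabla_\mu)=0$. Then (B2) identifies the space with $\operatorname{Ext}^\bullet(\Delta_\gamma,S_i\nabla_\mu)=\operatorname{Ext}^\bullet(\Delta_\gamma,\nabla_{s_i\mu})$. ∎

Taking Euler characteristics, the basis dual to the $\mathcal A_\gamma$ under $\langle\,,\rangle_n$ is
$$\mathcal B_\gamma=t^{\ell(u)}\,T_{u^{-1}}^{-1}z^{\gamma^-}\qquad(u\gamma^-=\gamma).\tag{3.3}$$
Put $f^\dagger=v^{\binom n2}\tau_{w_0}^{-1}\bigl(f(z_n,\dots,z_1)\bigr)$. The map $\dagger$ commutes with every $\tau_i$. Taking $u=w_\gamma w_0$ in (3.3) gives $(M^\gamma)^\dagger=v^{\operatorname{inv}\gamma}\mathcal B_\gamma$. Therefore
$$(f,g)_n=\langle f^\dagger,g\rangle_n.\tag{3.4}$$

**Lemma 3.3.** *If $\mu$ repeats an entry within a block, then $\Pi_J\nabla_\mu=0$. If $\mu$ is $J$-strict, then $\operatorname{Ext}^{-k}(\Delta_\gamma,\Pi_J\nabla_\mu)$ vanishes unless $\gamma=w\mu$ with $w\in W_J$ and $k=\ell(w_J)-\ell(w)$. In that case it is $\mathbb C\langle k\rangle$.*

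*Proof.* By (3.1) and Lemma 3.2(a), $\operatorname{Ext}^\bullet(X,\Pi_J\nabla_\mu)=0$ for $X\in\mathcal D_{<\|\mu\|}$. If $\mu$ repeats an entry within a block, then $\Pi_J\nabla_\mu$ itself lies in this subcategory, so it is zero.

Let $\mu$ be $J$-strict. We have just treated $\|\gamma\|<\|\mu\|$. If $\|\gamma\|\ge\|\mu\|$, then $\operatorname{Ext}^\bullet(\Delta_\gamma,-)$ kills $\mathcal D_{<\|\mu\|}$. So we may replace $\nabla_\mu$ by $\mathcal O(\mu)$, apply Lemma 3.1, and replace each $\mathcal O(w\mu)$ by $\nabla_{w\mu}$. Lemma 3.2(b) finishes the proof. ∎

Let $V=\mathbb C^n$, and let $V_j$ be the $B$-submodule spanned by the basis vectors $j,\dots,n$.

**Lemma 3.4.**

(a) *The object $\bigwedge^kV\otimes\nabla_\mu$ is filtered by the $\nabla_{\mu+\varepsilon_I}$ with $|I|=k$. On classes, $e_k(x)M^\mu=\sum_Iv^{\alpha+\beta}M^{\mu+\varepsilon_I}$, where*
$$\alpha=\#\{i<j:\ \mu_i=\mu_j,\ i\notin I,\ j\in I\},\qquad \beta=\#\{i<j:\ \mu_i+1=\mu_j,\ i\in I,\ j\notin I\}.$$

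(b) *If $E$ is a tensor product of exterior powers of the modules $V_j$, then $E\otimes R$ is filtered by the $\Delta_\gamma$.*

*Proof.* (a) Put $w=w_\mu$. By (B1), the object is filtered by the $S_w\mathcal O(\kappa)$ with $\kappa=\mu^++\varepsilon_{w^{-1}I}$. The permutation $w_\kappa$ fixes $\mu^+$ and has length $\alpha$. By (3.2), $\mathcal O(\kappa)\cong S_{w_\kappa}\mathcal O(\kappa^+)$. Since $w$ is shortest in its coset, $S_wS_{w_\kappa}=S_{ww_\kappa}$. Also $\operatorname{inv}(\mu+\varepsilon_I)=\operatorname{inv}\mu+\alpha-\beta$. Hence $S_w\mathcal O(\kappa)\cong\nabla_{\mu+\varepsilon_I}\langle\beta\rangle$, which gives both claims.

(b) Start with $\Delta_0=R$ and tensor with the factors in order of decreasing $j$. It suffices to show that, if $\gamma\in\mathbb N^n$ is supported on $[j,n]$, then $\bigwedge^kV_j\otimes\Delta_\gamma$ is filtered by the $\Delta_{\gamma+\varepsilon_I}$ with $I\subset[j,n]$.

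Let $u$ be the longest permutation of $[j,n]$ with $u\gamma^-=\gamma$. As $V_j$ is a $P_i$-module for $i\ge j$, the object is filtered by the $S_u\mathcal O(\kappa)$ with $\kappa=\gamma^-+\varepsilon_{u^{-1}I}$. The shortest $y$ with $y\kappa=\kappa^-$ permutes $[j,n]$ and fixes $\gamma^-$. By (3.2), $S_y\mathcal O(\kappa)\cong\mathcal O(\kappa^-)$. Since $u$ is longest, $S_u=S_{uy^{-1}}S_y$. Thus $S_u\mathcal O(\kappa)$ is a grading shift of $\Delta_{\gamma+\varepsilon_I}$. ∎

### 3.3 Vanishing and positivity

Call an object *admissible* if it has the form
$$\mathcal Y=\theta_\lambda\,S_u^{-1}\,\Pi_J\nabla_\mu,$$
where $\lambda$ is weakly decreasing, $\mu$ is $J$-strict, and $u^{-1}$ is increasing on each block. An *admissible class* is a power of $v$ times the class of such an object.

**Theorem 3.5.** *Let $\mathcal Y$ be admissible.*

1. *$\operatorname{Ext}^{>0}(\Delta_\gamma,\mathcal Y)=0$ for all $\gamma$.*
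2. *$H^{<0}(\mathcal Y)=0$. Hence $\operatorname{Ext}^{<0}(X,\mathcal Y)=0$ for every sheaf $X$.*

*Proof.* (1) Let $\mathcal C$ be the class of objects with this vanishing property. It contains $\Pi_J\nabla_\mu$ by Lemma 3.3. We show that $\mathcal C$ is stable under $S_i^{-1}$ and $\theta_\lambda$.

Let $Y\in\mathcal C$. We need $\operatorname{Ext}^{>0}(S_i\Delta_\gamma,Y)=0$. If $\gamma_i\le\gamma_{i+1}$, this holds because $S_i\Delta_\gamma=\Delta_{s_i\gamma}\langle1\rangle$. Otherwise the second triangle of (B2) reads $\Pi_i\Delta_\gamma\to\Delta_{s_i\gamma}\to\Delta_\gamma\to$. It gives $\operatorname{Ext}^{>0}(\Pi_i\Delta_\gamma,Y)=0$, and the first triangle then gives the claim.

Put $\boldsymbol\omega=S_{n-1}\cdots S_1\theta_{\varepsilon_1}$. The proof of (2.1) uses only the relations in (B1), so (2.1) holds for functors up to grading shift. Apply it to the longest $w$ with $w\gamma^-=\gamma$. Then $\gamma^-+\varepsilon_{w^{-1}(1)}$ is increasing, so $\boldsymbol\omega\Delta_\gamma$ is a grading shift of $\Delta_{(\gamma_2,\dots,\gamma_n,\gamma_1+1)}$. Thus $\boldsymbol\omega^{\pm1}$ preserve $\mathcal C$.

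Up to grading shift, $\theta_{\varepsilon_1+\dots+\varepsilon_k}=S_{\zeta^k}^{-1}\boldsymbol\omega^k$ and $\theta_{(-1,\dots,-1)}=\boldsymbol\omega^{-n}$. Every $\theta_\lambda$ with $\lambda$ decreasing is a product of these functors.

(2) We may assume $\lambda=0$. By Lemmas 3.4(a) and 3.3, and induction on $p$, the object $V^{\otimes p}\otimes\Pi_J\nabla_\mu$ is filtered by objects $\Pi_J\nabla_\kappa$ with $\kappa$ $J$-strict.

If $\gamma$ is strictly increasing, then $u\gamma$ is increasing on each block. Up to grading shift,
$$\operatorname{Ext}^k(\mathcal O(\gamma),V^{\otimes p}\otimes\mathcal Y)=\operatorname{Ext}^k(\Delta_{u\gamma},V^{\otimes p}\otimes\Pi_J\nabla_\mu).$$
Only $w=w_J$ can contribute in Lemma 3.3, so this space vanishes for $k\neq0$.

Now let $k$ be minimal with $H^k(\mathcal Y)\ne0$. The left side is then $\operatorname{Hom}_B(\mathbb C_\gamma,V^{\otimes p}\otimes H^k(\mathcal Y))$. The module $H^k(\mathcal Y)$ has a $B$-eigenvector. Tensor powers of $V$ have $B$-eigenvectors of every increasing weight in $\mathbb N^n$. So this Hom space is nonzero for some $p$ and some strictly increasing $\gamma$. Hence $k=0$. ∎

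We apply the theorem to two families of sheaves, using two published results.

**(W)** [W, Lemma 4.2] For $w\in S_N$, let $\mathcal S_w$ be the Kraśkiewicz–Pragacz module of the upper triangular Lie algebra. Its character is $\mathfrak S_w$. There is an exact sequence
$$0\to\mathcal S_w\to\bigotimes_{i<N}\textstyle\bigwedge^{l_i}\mathbb C^i\to Q\to0,$$
where $Q$ is filtered by modules $\mathcal S_y$ with $y\in S_N$ and $y^{-1}>w^{-1}$ lexicographically.

**(T)** For each $\lambda\in\mathbb Z^n$, the indecomposable exotic tilting object $\mathcal T_\lambda$ is a sheaf and is filtered by the $\Delta_\kappa$ [MR1]. These objects correspond to the Iwahori-constructible parity sheaves on the affine Grassmannian, which in characteristic zero are the intersection complexes [ABG, B, AR2, MR2]. Their graded multiplicities are therefore the $m_{\kappa\lambda}$. In our normalization,
$$\chi(\mathcal T_\lambda,\nabla_\kappa)=v^{\operatorname{inv}\kappa-\operatorname{inv}\lambda}\,m_{\kappa\lambda}.$$

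**Corollary 3.6.** *Let $y$ be an admissible class.*

(a) *$\langle\mathfrak S(z_n,\dots,z_1),y\rangle_n\in\mathbb N[v^{\pm1}]$ for every Schubert polynomial $\mathfrak S$ in $n$ variables.*

(b) *$(\underline M^\lambda,y)_n\in\mathbb N[v^{\pm1}]$ for every $\lambda\in\mathbb Z^n$.*

*Proof.* We may take $y=[\mathcal Y]$.

(a) Choose $N\ge n$ large. In (W), keep only the weight spaces supported on the first $n$ coordinates, and then reverse those coordinates. This operation is exact and produces $B$-modules. It turns the middle term into a module as in Lemma 3.4(b). Let $E_w$ be the image of $\mathcal S_w$.

Theorem 3.5(1), the long exact sequence and descending induction on $w^{-1}$ give $\operatorname{Ext}^{>0}(E_w\otimes R,\mathcal Y)=0$. The negative Ext groups vanish by Theorem 3.5(2). So the pairing is the graded dimension of $\operatorname{Ext}^0(E_w\otimes R,\mathcal Y)$.

(b) By (T), $(\underline M^\lambda,y)_n=v^{\operatorname{inv}\lambda}\chi(\mathcal T_\lambda,\mathcal Y)$. By Theorem 3.5, only $\operatorname{Ext}^0$ contributes. ∎

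**Example.** The admissible class $x_3x_4=[\nabla_{0011}]$ pairs with the key polynomial $\mathcal K_{0101}(z_4,\dots,z_1)$ to give $t^3+t^2-t$. With the Schubert polynomial $\mathfrak S_{0101}=\mathcal K_{0101}+\mathcal K_{0200}$ it gives $t^3+t^2$.

## 4. Flagged LLT polynomials

For $b,c\in\mathbb Z^n$, define $u$ from $b$ as in §1.4 and put
$$y_{b,c}=v^{\binom n2}x^{b^+}\tau_u^{-1}M^{-c}.$$
For $J$-strict $b,c$, put
$$y_{J,b,c}=\sum_{w\in W_J}(-v)^{\ell(w)}y_{b,wc}.$$
By Lemma 3.3, $\Pi_J$ acts on classes by
$$M^{-w_Jc}\longmapsto v^{\ell(w_J)}\sum_{w\in W_J}(-v)^{\ell(w)}M^{-wc}.\tag{4.1}$$
Flags increase along each block, so $y_{J,b,c}$ is an admissible class.

For $\nu=(J,b,c)$, write $y_\nu=y_{J,b,c}$. Let $N(\nu)$ count the pairs in which a box attacks a box or a flag cell.

**Proposition 4.1.** $\displaystyle\Bigl\langle\Omega\Bigl[\sum_kX_kZ_k\Bigr],\,y_\nu\Bigr\rangle_n=v^{N(\nu)}\,G_\nu[X_1,\dots,X_n;t^{-1}].$

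*Proof.* **Adding boxes.** Apply Lemma 3.4(a) to $M^{-w_Jc}$, using $e_k(z)=z_1\cdots z_n\,e_{n-k}(x)$, and then apply (4.1). Pairs of rows in one block contribute nothing to $\alpha+\beta$, because $w_Jc$ is strictly increasing on blocks. We get
$$e_k(z)\,y_{J,b,c}=\sum_Iv^{\sigma(c,I)}\,y_{J,b,c+\varepsilon_I}.\tag{4.2}$$
The sum is over $k$-sets $I$ such that $c+\varepsilon_I$ is $J$-strict. The exponent $\sigma(c,I)$ counts the pairs $i\in I$, $j\notin I$ such that $(i,c_i)$ attacks $(j,c_j)$.

**Removing a row.** Let $j=u(1)$, and let primes denote deletion of row $j$. We claim that, for $g\in\mathbb K[z_2,\dots,z_n]$ and all $b,c$,
$$\langle g,y_{b,c}\rangle_n=\delta_{b_j,c_j}\,\langle g,y_{b',c'}\rangle_{n-1},\tag{4.3}$$
where the right side uses the variables $x_2,\dots,x_n$.

By Lemma 2.1, $y_{b,c}$ is unchanged when both vectors are rotated by $b\mapsto(b_2,\dots,b_n,b_1-1)$. So both sides of (4.3) are invariant under rotation, and we may assume $j=1$ and $b_1=0$. Then $b_i<0$ for $i>1$. The left side becomes $v^{\binom n2}\langle g',M^{-c}\rangle_n$, where
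$$g'=\tau_{u^{-1}}^{-1}(x^{b^+}g)\in z_2\cdots z_n\,\mathbb K[z_2,\dots,z_n].$$
This space is spanned by the $\mathcal B_{\gamma'}$ in $x_2,\dots,x_n$ for which all entries of $\gamma'$ are positive. By (3.3), $\mathcal B_{\gamma'}=\mathcal B_{(0,\gamma')}$. Since $\operatorname{inv}(0,\gamma')=\operatorname{inv}\gamma'+n-1$, duality gives (4.3).

Products of symmetric functions of $Z_1,\dots,Z_n$ span $\mathbb K[z]$. Alternating (4.2), for singleton blocks, with (4.3) shows that $y_{b,c}$ pairs to zero with $\mathbb K[z]$ unless $c\le b$. The same holds for $y_{J,b,c}$, because $wc\le b$ implies $c\le b$.

If $c\le b$, then $(wc)_j=b_j$ forces $w(j)=j$ and $c_j=b_j$, since $j$ is the first row of its block. So (4.3) also holds for $y_{J,b,c}$.

**Counting fillings.** Pair $y_\nu$ with $\prod_{k,r}e_{a_{kr}}[Z_k]$, alternating (4.2) and (4.3). The result is $\sum_Uv^{\sigma(U)}$. Here $U$ runs over flagged fillings that are strict along rows and weak along columns, with $a_{kr}$ copies of the $r$th letter of $X_k$. The exponent $\sigma(U)$ is the sum of the exponents in (4.2). By (F), the removed rows would contribute nothing to it.

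Extend $U$ by $-\infty$ to the left of each row and by $+\infty$ to the right. The cells of two rows in different blocks form an alternating sequence $(s_p)$ in which each cell attacks the next. Put $\epsilon_p=1$ if $U(s_p)<U(s_{p+1})$, and $\epsilon_p=0$ otherwise.

A box $s_p$ contributes $\epsilon_{p-1}\epsilon_p$ to $\sigma(U)$. Row strictness prevents both factors from vanishing, so this contribution equals $\epsilon_p-(1-\epsilon_{p-1})$. Sum these terms over the boxes. An attacking pair of boxes contributes $1$ if its entries increase, and $-1$ otherwise. The remaining terms contribute $1$ for each box that attacks a flag cell. Thus
$$\sigma(U)=N(\nu)-2\,\#\{\text{boxes $s$ attacking boxes $s'$}:U(s)\ge U(s')\}.$$

Finally, fix the subshapes occupied by $X_1,X_2,\dots$. Inversions between different alphabets depend only on these subshapes. On each subshape, the standard involution $e_k\leftrightarrow h_k$ exchanges the generating function of these row-strict fillings with the ordinary LLT polynomial; this is superization [HHL, §§3–4]. Applying the involution in each $X_k$ proves the proposition. ∎

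### The basis $D_a$

By (1.2), the coefficient of $\xi^e$ in $D_a[\xi_1,\dots,\xi_n]$ is a Schubert coefficient of $\prod_kh_{e_k}[Z_k]$, so it is nonnegative. These products form a $\mathbb Z$-basis of $\mathbb Z[z]$, with leading monomials $z^e$. Hence the $D_a[\xi_1,\dots,\xi_n]$ form a $\mathbb Z$-basis of $\mathbb Z[\xi]$. Setting the last $z$-variable to zero shows that $D_{(a,0)}=D_a$.

Under the specialization $[\xi_1,\dots,\xi_r,Y,0,\dots,0]$, the kernel (1.2) is symmetric in $z_{r+1},\dots,z_n$. So only the indices $a=(\eta,\lambda)$ with $\lambda$ a partition survive. The products $s_\kappa[Z_{r+1}]\prod_{k\le r}h_{e_k}[Z_k]$ form a basis of these partially symmetric polynomials. Hence the $D_{\eta|\lambda}$ form a $\mathbb Z$-basis of $\mathbb Z[\xi_1,\dots,\xi_r]\otimes\operatorname{Sym}(Y)$.

By Lascoux's Cauchy identity [Las], the kernel (1.2) with $X_k=\xi_k$ also makes Demazure atoms dual to key polynomials. Vexillary Schubert polynomials are key polynomials [RS]. So if $(a_n,\dots,a_1)$ is a vexillary code, the coefficient of $D_a$ in any polynomial equals the coefficient of the atom indexed by $a$. This applies to all partitions $a$. Consequently Weyl symmetrization sends $D_a$ to $s_a$ if $a$ is a partition, and to zero otherwise.

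### Proof of Theorem C

Substitute (1.2) in Proposition 4.1 and apply Corollary 3.6(a). The coefficients of $G_\nu$ in the $D_a$ lie in $\mathbb N[v^{\pm1}]$. They lie in $\mathbb Z[t]$ because the $D_a$ form a $\mathbb Z$-basis. This proves part 1.

By [BH1, Theorem 7.6.6(b)], $\mathsf H_{\eta|\lambda}$ is a sum over tuples of ribbons of the polynomials $G_\nu[\xi_1,\dots,\xi_r,Y,0,\dots,0;t^{-1}]$, each multiplied by a monomial in $q,t$. Its monomial coefficients lie in $\mathbb N[q,t]$. So part 2 follows from part 1.

By (3.4), the coefficient of $M^\gamma$ in a Schubert polynomial $\mathfrak S$ is
$$v^{\binom n2}\langle\mathfrak S(z_n,\dots,z_1),\tau_{w_0}^{-1}M^\gamma\rangle_n .$$
The second argument is admissible, with singleton blocks. The $\mathcal A_\gamma$ are unitriangular over $\mathbb Z[t]$ with respect to monomials. So Corollary 3.6(a) gives part 3. ∎

## 5. From Knop's recursion to admissible classes

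### 5.1 The stable pairing

Let $\mathcal Z_m$ be the analogue of $\mathcal P_m$ in the variables $z_i$, and now let $Z_k=z_k+z_{k+1}+\cdots$. In a rank $n$ pairing, we truncate elements of $\mathcal P_m$ and $\mathcal Z_m$ to their first $n$ variables. For $g\in\mathcal Z_m$ and $F\in\mathcal P_m$, put $\langle g,F\rangle_\infty=\lim_n\langle g,F\rangle_n$. The next lemma shows that this $v$-adic limit exists. It is a form of the stable nonsymmetric plethysm formula of [BH1].

**Lemma 5.1.** *For $g\in\mathbb K[z_1,\dots,z_m]$, $f\in\mathbb K[x_1,\dots,x_m]$ and symmetric functions $\phi,\psi$,*
$$\bigl\langle g\,\phi[Z_{m+1}],\ f\,\psi[(1-t)\mathbf x]\bigr\rangle_\infty=\langle g,f\rangle_m\,\langle\phi,\psi\rangle_{\rm Hall}.$$

*Proof.* Put $A=x_1+\dots+x_m$. The kernel is the product of the kernels for the first $m$ and the last $n-m$ variables with $\Omega[(t-1)AZ_{m+1}]$. Take the constant term in the last variables first.

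On symmetric functions, the constant term pairing tends to the Hall–Littlewood scalar product [M2, VI.9, at $q=0$]. That product satisfies $\langle\phi,\psi[(1-t)X]\rangle_t=\langle\phi,\psi\rangle_{\rm Hall}$. The inner constant term therefore tends to
$$\bigl\langle\phi[X]\,\Omega[(t-1)AX],\ \psi[X+(1-t)A]\bigr\rangle_{\rm Hall}=\langle\phi,\psi\rangle_{\rm Hall}.\qquad∎$$

The lemma for $m+1$, together with (2.2), gives
$$\langle z_{m+1}g,F\rangle_\infty=0\qquad(g\in\mathcal Z_{m+1},\ F\in\mathcal P_m).\tag{5.1}$$

Define
$$\Sigma_m=(1-t)\bigl(1+T_m+T_{m+1}T_m+\dots+T_{n-1}\cdots T_m\bigr).$$
This operator is $\mathcal P_{m-1}$-linear. For $k\ge1$ it sends $x_m^k$ to the Hall–Littlewood function $h_k[(1-t)(x_m+\dots+x_n)]$. So it defines a map $x_m\mathcal P_m\to\mathcal P_{m-1}$ compatible with truncation.

For $g\in\mathcal Z_{m-1}$, self-adjointness gives $\langle g,\Sigma_mF\rangle_n=(1-t^{n-m+1})\langle g,F\rangle_n$. Hence
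$$\langle g,\Sigma_mF\rangle_\infty=\langle g,F\rangle_\infty\qquad(g\in\mathcal Z_{m-1},\ F\in x_m\mathcal P_m).\tag{5.2}$$

The quadratic and braid relations give
$$\tau_m\cdots\tau_{n-1}\tau_{n-1}\cdots\tau_m=1+(v-v^{-1})\sum_{j=m}^{n-1}\tau_j\cdots\tau_{m+1}\tau_m\tau_{m+1}\cdots\tau_j .$$
On polynomials symmetric in $x_{m+1},\dots,x_n$, this operator equals $t^{-1}(1-\Sigma_m)$. Also $\Phi_m=x_m\tau_{m-1}^{-1}\cdots\tau_1^{-1}$ maps $\mathcal P_m$ into $x_m\mathcal P_m$. So (1.1) becomes
$$\tilde E_\mu=\bigl(1+q^{\mu_m}t^{m-j}(\Sigma_m-1)\bigr)\Phi_m\tilde E_{\mu^\flat}.\tag{5.3}$$

Call $f\in\mathcal P_m$ *marked of level $m$* if $f=\Psi_k\cdots\Psi_1\,1$, where
$$\Psi_i\in\{\Phi_{m_i},\ (\Sigma_{m_i}-1)\Phi_{m_i}\},\qquad m_1\le\dots\le m_k\le m .$$
If $\mu$ vanishes beyond position $m$, then each term in the expansion of (5.3) is a monomial in $q,t$ times a marked element of level $m$.

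### 5.2 The comparison

**Proposition 5.2.** *Let $f$ be marked of level $m$, let $w\in S_m$, and let $L\ge m$. There are an integer $n\ge L$ and an admissible class $y$ in $n$ variables such that*
$$\langle g,\tau_w^{-1}f\rangle_\infty=\langle g,y\rangle_n\qquad\text{for all }g\in\mathcal Z_L .$$

*Proof.* Let $\nu$ have $n\ge m$ rows. Say that $F\in\mathcal P_m$ *represents $\nu$ at level $m$, with exponent $k$*, if
$$\Bigl\langle\Omega\Bigl[\sum_{i\le m+1}X_iZ_i\Bigr],F\Bigr\rangle_\infty=v^k\,G_\nu[X_1,\dots,X_{m+1},0,\dots;t^{-1}].$$
When $n=m$, the right side ignores $X_{m+1}$. Products of symmetric functions of $Z_1,\dots,Z_{m+1}$ span $\mathcal Z_m$. By Proposition 4.1, the condition is therefore equivalent to
$$\langle g,F\rangle_\infty=v^{k-N(\nu)}\langle g,y_\nu\rangle_n\qquad\text{for all }g\in\mathcal Z_m.\tag{5.4}$$

**Step 1: three moves.** Suppose $F$ represents $\nu$ at level $m$ with exponent $k$. Put $\Phi'_m=x_1\tau_1\cdots\tau_{m-1}$.

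**(M1)** *Add an empty row, as a new block, so that it receives flag $m+1$. Then $F$ represents the new tuple at level $m+1$, with exponent $k$.*

By (5.1), we may replace $Z_{m+2}$ by $Z_{m+1}$. So on both sides the effect is to replace $X_{m+1}$ by $X_{m+1}+X_{m+2}$.

**(M2)** *If $F\in x_m\mathcal P_m$, then $\Sigma_mF$ represents $\nu$ at level $m-1$, with exponent $k$.*

This is (5.2).

**(M3)** *Suppose the rows with flags $1,\dots,m$ all have $b_i=0$. Let $\nu'$ be obtained by appending a box to the row with flag $m$. Then $\Phi'_mF$ represents $\nu'$ at level $m$, with exponent $k+m-1$.*

The lengthened row now has flag $1$. So $u=u's_1\cdots s_{m-1}$, with lengths adding, and $y_{\nu'}=\Phi'_my_\nu$. The new box attacks exactly $m-1$ flag cells and no box, and no box attacks the new flag cell. Hence $N(\nu')=N(\nu)+m-1$.

For $g\in z_1\mathcal Z_m$, condition (5.4) for $\nu'$ now follows by moving $\Phi'_m$ across the pairing. For $g$ independent of $z_1$, both sides vanish. The left side does so because $x_1$ divides $\Phi'_mF$, and the right side by (4.3).

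**Step 2: induction.** Let $w_0^{(m)}$ be the longest element of $S_m$, and put
$$\Theta_m=x_1\cdots x_m\,\tau_{w_0^{(m)}}^{-1}.$$
We have $\Phi_m=x_m\tau_{m-1}^{-1}\cdots\tau_1^{-1}$ and $\Phi'_m=\tau_1^{-1}\cdots\tau_{m-1}^{-1}x_m$. It follows that $\Theta_m=\Phi'_m\Theta_{m-1}=\Theta_{m-1}\Phi_m$. Since $\Theta_{m-1}$ commutes with $\Sigma_m$,
$$\Theta_m\Phi_m=\Phi'_m\Theta_m,\qquad \Theta_m(\Sigma_m-1)\Phi_m=\Phi'_m(\Sigma_m-1)\Theta_m.\tag{5.5}$$

Call $\nu$ *$m$-normal* if exactly $m$ rows have $b_i=0$, these rows are nonempty, and all other rows have $b_i<0$. We claim that, if $f$ is marked of level $m$, then $F=\Theta_mf$ represents an $m$-normal tuple at level $m$.

At level $0$, the element $1$ represents the empty tuple. Suppose the claim holds for $f$ at level $m$, with tuple $\nu$. There are three inductive steps.

*Raising the level.* We have $\Theta_{m+1}f=\Phi'_{m+1}F$. Use (M1) to insert an empty row with $b_i=0$ as the first block, and then use (M3).

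*Applying $\Phi_m$.* Use (5.5) and (M3).

*Applying $(\Sigma_m-1)\Phi_m$.* Let $C$ be the block containing the row with flag $m$. This row is the first row of $C$. Let $s^-$ be its last box. By (M3), $\Phi'_mF$ represents the tuple $\nu'$ with a new box $s$ to the right of $s^-$.

Next apply (M2) to $F$, insert an empty row with $b_i=0$ directly after $C$ by (M1), and apply (M3). This shows that $\Phi'_m\Sigma_mF$ represents the tuple $\nu''$ in which $s$ is a separate block directly after $C$. The exponent is the same as for $\nu'$.

Let $\nu'''$ be obtained from $\nu$ by placing $s$ in a new first row of $C$, in the column of $s^-$. In all three tuples $s$ has content $0$ and flag $1$. The attacking pairs of boxes are also the same, since all old boxes have negative content. Flags greater than $m$ impose no condition at level $m$.

Tableaux on $\nu''$ with $U(s^-)\le U(s)$ are therefore the tableaux on $\nu'$, and the remaining ones are the tableaux on $\nu'''$. So $\Phi'_m(\Sigma_m-1)F$ represents $\nu'''$. By (5.5), this is the element we need.

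After each of the three steps, one row has $b_i=1$. Move all blocks up to and including its block to the end, and lower their contents by one. This preserves attacks and flags, hence $G_\nu$, and restores normality. The claim follows.

**Step 3: removing $\Theta_m$.** Use (M1) to insert $L-m$ empty rows with $b_i=-1$ as the last blocks. Then $\Theta_mf$ represents a tuple $\nu=(J,b,c)$ at level $L$. The adjoint of $\tau_w^{-1}\Theta_m^{-1}$ preserves $\mathcal Z_L$. By (5.4), the required identity holds with $y$ equal to a power of $v$ times $\tau_w^{-1}\Theta_m^{-1}y_\nu$.

The vector $b^+$ begins with $m$ zeros, and its other entries are negative. Also $u(1)>\dots>u(m)$, so $u=u_0w_0^{(m)}$ with $u_0$ shortest in $uS_m$. Thus, up to a power of $v$,
$$y=x^{\,b^+-\varepsilon_1-\dots-\varepsilon_m}\;\tau_{u_0w}^{-1}\,[\Pi_J\nabla_{-w_Jc}].$$
The exponent of $x$ is weakly decreasing. Replacing $u$ by $u_0w$ only permutes the flags $1,\dots,m$ among first rows of distinct blocks. So $(u_0w)^{-1}$ is increasing on each block, and $y$ is admissible. ∎

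## 6. Proof of Theorem A

Let $\lambda$ vanish beyond position $L$. By [K2], $\underline M^\lambda$ is a polynomial symmetric in $x_{L+1},\dots,x_n$, and $m_{(\kappa,0),(\lambda,0)}=m_{\kappa\lambda}$ for $\kappa\in\mathbb N^n$.

Put $g_n=(\underline M^\lambda)^\dagger$ in rank $n$. This is a polynomial in $z$, symmetric in $z_{L+1},\dots,z_n$. For $\kappa\in\mathbb N^n$ we have $M^{(\kappa,0)}=M^\kappa$. So (2.2) and (3.4) give
$$\langle g_{n+1}|_{z_{n+1}=0},M^\kappa\rangle_n=m_{\kappa\lambda}=\langle g_n,M^\kappa\rangle_n .$$
The $g_n$ are therefore the truncations of one element $g\in\mathcal Z_L$.

Let $f$ be marked, and enlarge $L$ if necessary. By Proposition 5.2 and Corollary 3.6(b),
$$\lim_{N\to\infty}(\underline M^\lambda,f)_N=\langle g,f\rangle_\infty=(\underline M^\lambda,y)_n\in\mathbb N[v^{\pm1}].$$

It remains to exclude negative powers of $v$. Put $F_\mu=\tau_{w_\mu}^{-1}\tilde E_\mu$. Lemma 2.1 in rank $m$ gives $\Phi_m\tau_{w_{\mu^\flat}}=\tau_{w_\mu}x_j$, with $j$ as in (1.1). Moreover $\tau_{w_\mu}=\tau_{w'}\tau_{m-1}\cdots\tau_j$ with $w'\in S_{m-1}$, and $\tau_{w'}$ commutes with $\Sigma_m$. With $Q=T_{m-1}\cdots T_j$, equation (5.3) becomes
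$$F_\mu=\bigl(1+q^{\mu_m}t^{m-j}Q^{-1}(\Sigma_m-1)Q\bigr)x_jF_{\mu^\flat}.$$
Both $T_i$ and $tT_i^{-1}$ preserve $\mathbb Z[t][x]$. By induction,
$$F_\mu\in\mathbb Z[q,t][x],\tag{6.1}$$
and the same holds for each of its $2^{|\mu|}$ terms.

Finally, $\tau_w\,\mathbb Z[v][x]\subset\sum_\kappa\mathbb Z[v]M^\kappa$ for every $w$. Indeed, $\mathbb Z[v][x]$ is spanned by the $T_{w_\kappa}x^{\kappa^+}$. The $\mathbb Z[v]$-span of the $\tau_y$ is stable under right multiplication by each $T_i$. And $\tau_yx^{\kappa^+}$ is a nonnegative power of $v$ times $M^{y\kappa^+}$.

So every term of $\tilde E_\mu=\tau_{w_\mu}F_\mu$ has coefficients in $\mathbb Z[q,v]$ in the basis $M^\kappa$. Since $m_{\kappa\lambda}\in\mathbb Z[v]$, no negative power of $v$ occurs. ∎

## 7. Proof of Theorem B

### 7.1 Normalizations

Let $E_\eta$ be the monic nonsymmetric Macdonald polynomial in the conventions of [L, §2]. By [K1, K2],
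$$\mathcal E_\eta:=v^{\operatorname{inv}\eta}\tilde E_\eta=C_\eta E_\eta,\qquad C_\eta=\prod_i\prod_{j=1}^{\eta_i}\bigl(1-q^{\eta_i-j+1}t^{l(i,j)+1}\bigr),$$
where
$$l(i,j)=\#\{k<i:j\le\eta_k+1\le\eta_i\}+\#\{k>i:j\le\eta_k\le\eta_i\}.$$
By (6.1), $\mathcal E_\eta=T_{w_\eta}F_\eta$ lies in $\mathbb Z[q,t][x]$.

Given $(a;\lambda)$, let $\eta=(a,0,\dots,0,\lambda_{\ell(\lambda)},\dots,\lambda_1)\in\mathbb N^n$. Let $I=\operatorname{inv}(\eta_{m+1},\dots,\eta_n)$, and let $n_i$ be the multiplicity of $i$ in this tail. In $n$ variables, Lapointe's integral form is
$$J_{a;\lambda}=\frac{C_{a;\lambda}}{t^I\prod_{i\ge0}[n_i]_t!}\sum_{w\in S_{\{m+1,\dots,n\}}}T_wE_\eta,\qquad C_{a;\lambda}=\prod_s\bigl(1-q^{\operatorname{arm}(s)}t^{\operatorname{leg}(s)+1}\bigr).$$
The product runs over the squares of the diagram. The arm counts the squares and any circle to the right of $s$. The leg counts the squares below $s$. If the row of $s$ has a circle, the leg also counts the circles of smaller label in the column of $s$.

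**Lemma 7.1.** *For $g\in\mathcal Z_m$ we have $\langle g,J_{a;\lambda}\rangle_\infty=\langle g,\mathcal E_{(a,\lambda)}\rangle_\infty$.*

*Proof.* Suppose a composition $\kappa$ has $\kappa_i<\kappa_{i+1}$, and put $d=q^{\kappa_{i+1}-\kappa_i}t^{l(i+1,\kappa_i+1)}$. The standard intertwining formula [L, §2] is
$$T_iE_\kappa=\frac{t-1}{1-d}E_\kappa+tE_{s_i\kappa}.$$
Only one hook factor changes under $s_i$, and $C_\kappa/C_{s_i\kappa}=(1-td)/(1-d)$. For $i>m$ we have $T_ig=tg$, and therefore $\langle g,\mathcal E_\kappa\rangle_n=t\langle g,\mathcal E_{s_i\kappa}\rangle_n$. Sorting the tail of $\eta$ gives
$$\langle g,J_{a;\lambda}\rangle_n=\frac{C_{a;\lambda}}{C_\eta}\cdot\frac{[n-m]_t!}{\prod_{i\ge0}[n_i]_t!}\;\langle g,\mathcal E_{(a,\lambda)}\rangle_n .$$
The second factor tends to $1/b_\lambda$, where $b_\lambda=\prod_{i\ge1}\prod_{k=1}^{n_i}(1-t^k)$.

Now compare $C_\eta$ with $C_{a;\lambda}$. The factors from the rows $a_i$ agree. In a row coming from $\lambda$, the factor of $C_\eta$ in column $j\ge2$ equals the factor of $C_{a;\lambda}$ in column $j-1$, and the factor in column $1$ tends to $1$. The remaining factors of $C_{a;\lambda}$ come from the last squares of these rows, and their product is $b_\lambda$. So $C_{a;\lambda}/C_\eta\to b_\lambda$. ∎

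### 7.2 Positivity

By Lemma 5.1 and (3.4) in rank $m$, we have
$$(f\phi[\mathbf x],\varphi F)=\langle f^\dagger\phi[Z_{m+1}],F\rangle_\infty\qquad(F\in\mathcal P_m).$$
Apply this to $s^*_{b;\kappa}$. Put $u=w_bw_0^{(m)}\in S_m$ and
$$\mathsf s=\det\bigl(h_{\gamma_i-i+j}[Z_{m+1-k_i}]\bigr)\in\mathcal Z_m .$$
Since $\tau_{w_b}\tau_{w_0^{(m)}}^{-1}=\tau_{u^{-1}}^{-1}$, Lemma 7.1 gives
$$K_{(b;\kappa),(a;\lambda)}=\bigl\langle\mathsf s,\ t^{\ell(u)}T_u^{-1}\mathcal E_{(a,\lambda)}\bigr\rangle_\infty.\tag{7.1}$$
Both arguments have coefficients in $\mathbb Z[q,t]$. So only nonnegative integer powers of $t$ occur in (7.1).

In rank $n\ge m+\ell(\gamma)$, the polynomial $\mathsf s$ is the flagged Schur polynomial of shape $\gamma$ in $(z_n,\dots,z_1)$, with row bounds $n-m+k_i$. We show that it is a Schubert polynomial.

Consecutive bounds differ by $0$ or $1$. By column strictness, we may raise the bounds within each group of equal rows to the last bound in that group, without changing the set of tableaux. Write $\gamma=(p_1^{m_1},p_2^{m_2},\dots)$, and let $f_r$ be the resulting bound for the $r$th group. Then
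$$f_r\ge m_1+\dots+m_r,\qquad 0\le f_r-f_{r-1}\le m_r .$$
A flagged Schur polynomial is a vexillary Schubert polynomial whenever $f_r\ge m_1+\dots+m_r$ and $0\le f_r-f_{r-1}\le m_r+p_{r-1}-p_r$ [M1, Ch. I and (4.9)]. So $\mathsf s$ is one.

Finally, $\mathcal E_{(a,\lambda)}$ is an $\mathbb N[q,v]$-combination of marked elements of level $m+\ell(\lambda)$. Apply Proposition 5.2 to each of them, with $w=u$ and $L$ large. Corollary 3.6(a) shows that (7.1) lies in $\mathbb N[q,v^{\pm1}]$. It therefore lies in $\mathbb N[q,t]$. ∎

## References

[A] P. Alexandersson, *Counterexamples to flagged LLT and nonsymmetric Macdonald atom positivity*, arXiv:2611.16899.

[ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).

[AR1] P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, arXiv:1602.04412.

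[AR2] P. Achar, L. Rider, *The affine Grassmannian and the Springer resolution in positive characteristic*, arXiv:1408.7050.

[B] R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).

[BH1] J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger, *Flagged LLT polynomials, nonsymmetric plethysm, and nonsymmetric Macdonald polynomials*, arXiv:2506.09015.

[BH2] J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger, *The nonsymmetric shuffle theorem*, arXiv:2509.24040.

[BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[CM] E. Carlsson, A. Mellit, *A proof of the shuffle conjecture*, J. Amer. Math. Soc. 31 (2018).

[GH] I. Grojnowski, M. Haiman, *Affine Hecke algebras and positivity of LLT and Macdonald polynomials*, preprint, 2007.

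[H] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[HHL] J. Haglund, M. Haiman, N. Loehr, *A combinatorial formula for Macdonald polynomials*, J. Amer. Math. Soc. 18 (2005).

[K1] F. Knop, *Integrality of two variable Kostka functions*, arXiv:q-alg/9603027.

[K2] F. Knop, *Composition Kostka functions*, arXiv:math/0403072.

[L] L. Lapointe, *m-Symmetric functions, non-symmetric Macdonald polynomials and positivity conjectures*, arXiv:2206.05177 (revised version, with the multi-Schur definition).

[Las] A. Lascoux, *Double crystal graphs*, in Studies in Memory of Issai Schur, Birkhäuser, 2003.

[LP] L. Lapointe, L. Pena, *A proof of the m-symmetric Macdonald positivity at t = 1*, arXiv:2608.10223.

[LT] B. Leclerc, J.-Y. Thibon, *Littlewood–Richardson coefficients and Kazhdan–Lusztig polynomials*, Adv. Stud. Pure Math. 28 (2000).

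[M1] I. G. Macdonald, *Notes on Schubert Polynomials*, LaCIM, 1991.

[M2] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[MR1] C. Mautner, S. Riche, *On the exotic t-structure in positive characteristic*, arXiv:1412.6818.

[MR2] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, arXiv:1501.07369.

[RS] V. Reiner, M. Shimozono, *Key polynomials and a flagged Littlewood–Richardson rule*, J. Combin. Theory Ser. A 70 (1995).

[W] M. Watanabe, *Tensor product of Kraśkiewicz and Pragacz's modules*, arXiv:1410.7981.
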